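# The Jacquet–Langlands isogeny at Eisenstein primes and Ogg's conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a formula for the Tate module of the Jacobian of a Shimura curve of squarefree level, corrected by its Shimura subgroup, at every Eisenstein maximal ideal of odd residue characteristic. The formula involves only the Galois representation and its monodromy operators. As a consequence, Ogg's conjecture on the kernel of Ribet's isogeny, which is false in general, holds at all Eisenstein primes of residue characteristic at least 5. We also prove an analogue of Stevens' conjecture for Shimura curves, up to isogenies of 2-power degree.

## 1. Introduction

Let $N$ be squarefree. Call a divisor $S$ of $N$ *even* or *odd* according to its number of prime factors. Let $\mathcal O_S$ be an Eichler order of level $N/S$ in the quaternion algebra over $\mathbb Q$ of discriminant $S$. For even $D$, let $J^D$ be the Jacobian of the Shimura curve $X^D=X_0^D(N/D)$. Thus $J^1=J_0(N)$.

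Ribet [R1] proved that $J^D$ is isogenous to the $D$-new quotient of $J_0(N)$, but his proof gives no information about the isogeny. For $N=pq$ with $p\in\{2,3,5,7,13\}$, Ogg [Og] predicted an isogeny $J_0(pq)^{\rm new}\to J^{pq}$ whose kernel is a specific subgroup of the image $\overline{\mathcal C}$ of the cuspidal group. For $\ell\ge5$, the $\ell$-part of his group is $\mathbb Z_\ell/(p+1)\oplus\mathbb Z_\ell/(q+1)$.

### Previous results

Helm [He] computed the Tate modules of the new parts of the $J^D$ at all non-Eisenstein maximal ideals of residue characteristic greater than 3. Klosin and Papikian [KP2] showed that Ogg's prediction can fail at a non-Eisenstein ideal.

Ogg's group is supported at Eisenstein ideals. There the known results on the isogeny concern $N=pq$:

* González–Rotger [GR] and González–Molina [GM] computed the kernel in genus 2 and 3. Klosin and Papikian [KP1] computed its odd part for $N=65$.
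* Yoo [Y1] proved, under congruence and power-residue hypotheses, that every kernel contains the $\ell$-part of Ogg's group. He also proved multiplicity one for $J^{pq}$ in several cases, extending an argument of Ribet.
* Klosin and Papikian [KP2] gave an upper bound for the kernel, conditional on an isomorphism of character groups and on $J^{\rm new}/J^{\rm new}[\mathfrak m]\cong J^{\rm new}$.

Ogg's conjecture on the rational torsion of $J_0(N)$ is a different statement. It was recently proved using $q$-expansions [NNWZZ].

### The main theorem

Fix an odd prime $\ell$ and a sign $a_v=\pm1$ for each prime $v\mid N$. Let $\mathcal F$ be the set of weight 2 newforms $f$ over $\overline{\mathbb Q}_\ell$, of level $\Gamma_0(N_f)$ with $N_f\mid N$, such that
$$a_r(f)\equiv r+1\quad(r\nmid N\ell),\qquad a_v(f)=a_v\quad(v\mid N_f).$$
Let $\mathbb T\subset\prod_{\mathcal F}\overline{\mathbb Q}_\ell$ be the $\mathbb Z_\ell$-algebra generated by the $T_r$, $r\nmid N\ell$. If nonzero, it is local, with maximal ideal $\mathfrak m$ and residue field $\mathbb F_\ell$.

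For even $S$, start with $T_\ell J^S$. For odd $S$, start with the module of degree zero $\mathbb Z_\ell$-divisors on the class set $\mathrm{Cl}(\mathcal O_S)$. Let $H_S$ be the direct summand on which every $T_r-r-1$ is topologically nilpotent and the Atkin–Lehner involutions act by
$$w_v=a_v\quad(v\mid S),\qquad w_v=-a_v\quad(v\mid N/S).$$
As the signs vary, these summands exhaust the Eisenstein part.

Let $\rho:G_{\mathbb Q}\to\mathrm{GL}_2(\mathbb T[1/\ell])$ be the associated representation, in a basis in which complex conjugation is $\mathrm{diag}(-1,1)$. The monodromy operator at $v\mid N$ is nilpotent, so we can write it as
$$\mathsf n_v=\begin{pmatrix}x_vy_v&-x_v^2\\ y_v^2&-x_vy_v\end{pmatrix},\qquad x_v,y_v\in\prod_{\mathcal F}\overline{\mathbb Q}_\ell .$$
Give each $x_v$ degree $-1$ and each $y_v$ degree $+1$. Define $R_S^k$ to be the $\mathbb T$-span of the monomials $\prod_{v\mid N}x_v^{i_v}y_v^{j_v}$ of degree $k$ in which $i_v+j_v$ is odd exactly when $v\mid S$. For even $D$, the module of column vectors
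$$M_D=R_D^0\oplus R_D^2$$
is stable under $\rho$, by Lemma 2.1 below.

Finally, let $\Gamma$ be the norm one group of $\mathcal O_D$. A character of $H_1(X^D(\mathbb C),\mathbb Z)$ is *congruence* if it is trivial on a congruence subgroup of $\Gamma$. These characters form a finite subgroup $\Sigma\subset J^D$, the *Shimura subgroup*. Put $J^D_\circ=(J^D/\Sigma)^\vee$. The corresponding lattice $H_D^\circ\subset H_D$ is the common kernel of the congruence characters. For most choices of signs $H_D^\circ=H_D$; see Lemma 3.1.

**Theorem A.** *Let $N$ be squarefree, $\ell$ odd, and the signs arbitrary.*

1. *For every even $D\mid N$, we have $H_D^\circ\cong R_D^0\oplus R_D^2$ as $\mathbb T[G_{\mathbb Q}]$-modules.*
2. *For every odd $S\mid N$, we have $H_S\cong R_S^1$ as $\mathbb T$-modules.*
3. *The $\mathfrak m$-part of $\mathrm{Hom}_{\mathbb Q}(J^1_\circ,J^D_\circ)\otimes\mathbb Z_\ell$ is $R_D^0$. If $u\in R_D^0$ comes from an isogeny from the $D$-new quotient of $J^1_\circ$, the $\mathfrak m$-part of its kernel is $M_D/uM_1$.*

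For example, when $D=N=pq$ the formula reads
$$H_{pq}^\circ\cong(x_py_q\mathbb T+x_qy_p\mathbb T)\ \oplus\ (y_py_q\mathbb T+x_py_q^3\mathbb T+x_qy_p^3\mathbb T).$$
We make no Gorenstein or multiplicity one hypothesis, and $\ell$ may equal 3 or divide $N$. The case $D=1$ is essentially due to Ohta [Oh], Yoo [Y2] and Vatsal [Va].

**Theorem B (Ogg's conjecture at Eisenstein primes).** *Let $p\ne q$ be any primes. There is a Hecke-equivariant isogeny $\pi:J_0(pq)^{\rm new}\to J^{pq}$ over $\mathbb Q$ with the following property. For every prime $\ell\ge5$ not dividing $\gcd(p-1,q-1)$, the Eisenstein part of $(\ker\pi)[\ell^\infty]$ lies in $\overline{\mathcal C}$ and is isomorphic to $\mathbb Z_\ell/(p+1)\oplus\mathbb Z_\ell/(q+1)$.*

In Ogg's cases $p-1$ divides 12, so this covers every $\ell\ge5$.

**Theorem C.** *Let $E$ be an elliptic curve of conductor $N$ that is an optimal quotient of $J_\circ^D$, and let $\ell$ be odd.*

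1. *Among the curves $E'$ that are $\ell$-power isogenous to $E$, the curve $E$ maximizes $\prod_{p\mid D}\mathrm{ord}_p\Delta_{\min}(E')$. Among the maximizers, it is the unique one of least Faltings height.*
2. *If $E[\ell]$ is reducible and $p\mid D$, the map of component groups $\Phi_p(J^D_\circ)\to\Phi_p(E)$ is surjective on $\ell$-parts.*

For $D=1$, part 1 is Vatsal's theorem toward Stevens' conjecture [Va]. Part 2 concerns a question of Ribet and Takahashi, which Takahashi [Ta] settled for $J^D$ when $E[\ell]$ is irreducible.

We prove nothing at $\ell=2$. At $\ell=3$ we do not compare Theorem A with Ogg's prediction.

### Method

We show that, after adding auxiliary level, $H_D$ is generated as a Galois module by its toric parts at the primes dividing $D$. A missing quotient would receive a Heegner point Kolyvagin system of negative core rank. That system must vanish, which forces the quotient to be congruence. This also gives Ihara's lemma at Eisenstein primes. An induction through definite and indefinite quaternion algebras then proves Theorem A.

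The use of Heegner points to exclude multiplicative subgroups is due to Vatsal [Va]. The vanishing principle for Kolyvagin systems is due to Mazur and Rubin [MR]. The use of auxiliary primes follows Helm [He].

## 2. Galois lattices

Put $F=\mathbb T[1/\ell]$ and $V=F^2$. The *$S$-new part* of an $F$-module is the summand belonging to the forms with $S\mid N_f$. The $S$-new quotient of a lattice is its image in that summand. By the Jacquet–Langlands correspondence, $H_S[1/\ell]$ is isomorphic to the $S$-new part of $V$ for even $S$, and of $F$ for odd $S$. Oldforms occur only once because the signs are fixed.

Write $e^\pm$ for the idempotents of complex conjugation, and $L^\pm=e^\pm L$. The image of $\mathbb Z_\ell[G_{\mathbb Q}]$ has the standard form [BC, Ch. 1]
$$\mathcal A=\begin{pmatrix}\mathbb T&B\\ C&\mathbb T\end{pmatrix},$$
where $B,C$ are lattices in $F$ and $BC\subset\mathfrak m$ has finite index. Its simple modules are $\mu_\ell$ and $\mathbb Z/\ell$.

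We have $\mathsf n_v=\rho(\tau_v)-1$ for a suitable inertia element $\tau_v$. For $v\ne\ell$, take a generator of the $\ell$-part of tame inertia. At $\ell$, all forms in $\mathcal F$ are ordinary, so on inertia $V$ is an extension of $F$ by $F(1)$. Its monodromy is the valuation of the Kummer class, which is zero for good reduction. So we take $\tau_\ell$ to fix all $\ell$-power roots of units of $\mathbb Q_\ell^{\rm ur}$ and to move $\ell^{1/\ell}$.

In particular $x_v^2\in B$, $y_v^2\in C$ and $x_vy_v\in\mathfrak m$. The vector $(x_v,y_v)$ is nonzero exactly at the $v$-new forms, and
$$\mathsf n_v(b,c)=(y_vb-x_vc)\,(x_v,y_v).\tag{2.1}$$

**Lemma 2.1** (compare [WWE]). *We have $B=\sum_v x_v^2\mathbb T$ and $C=\sum_v y_v^2\mathbb T$.*

*Proof.* If the first equality fails, then $B\oplus\mathbb T$ has a quotient that is a nonsplit extension of $\mathbb Z/\ell$ by $\mu_\ell$ on which every $\tau_v$, including $\tau_\ell$, acts trivially. Its class in $\mathbb Q^\times/\mathbb Q^{\times\ell}$ is a unit at every prime, hence trivial.

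If the second equality fails, then $\mathbb T\oplus C$ has a quotient that is a nonsplit extension of $\mu_\ell$ by $\mathbb Z/\ell$, unramified outside $\ell$. By ordinarity it splits on inertia at $\ell$. This contradicts Herbrand's theorem that the inverse cyclotomic eigenspace of the $\ell$-class group of $\mathbb Q(\mu_\ell)$ is zero. ∎

Thus $R_1^0=\mathbb T$, and $R_1^{2j}=C^j$ and $R_1^{-2j}=B^j$ for $j>0$. When $k$ has the parity of $S$, the module $R_S^k$ has rank one on the $S$-new part and vanishes elsewhere. For $v\nmid S$,
$$R_{Sv}^k=x_vR_S^{k+1}+y_vR_S^{k-1}.\tag{2.2}$$

If $\mathcal F$ contains a $v$-new form, then the decomposition group at $v$ acts on its representation with characters $\lambda\epsilon$ and $\lambda$. Here $\epsilon$ is the cyclotomic character, and $\lambda$ is unramified with $\lambda(\mathrm{Frob}_v)=a_v$. Modulo $\ell$ this pair is $\{1,\epsilon\}$. Hence $a_v=-1$ forces $v\equiv-1\pmod\ell$.

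**Lemma 2.2.** *Let $v\mid N$ with $v\not\equiv1\pmod\ell$.*

1. *Let $L$ be a $v$-new Galois-stable lattice, and put $L^t=L\cap\mathsf n_vL[1/\ell]$. Then $L=L^t\oplus L^{a_v}$ and $L^t\subset L^{-a_v}+\mathrm{rad}(\mathcal A)L$.*
2. *If $a_v=1$, then $y_v\in x_vC$, and $R_{Sv}^k=x_vR_S^{k+1}$ for $v\nmid S$. If $a_v=-1$, then $x_v\in y_vB$, and $R^k_{Sv}=y_vR_S^{k-1}$. In both cases $R_{Sv}^k$ is isomorphic to the $v$-new quotient of $R_S^{k+a_v}$.*

*Proof.* We may assume that $v$-new forms exist. Choose $g$ in the decomposition group with $\epsilon(g)\not\equiv1\pmod\ell$. On the $v$-new part, a polynomial $e\in\mathbb Z_\ell[g]$ is a projector onto the image of $\mathsf n_v$. Comparing the actions on the two simple modules gives $e\equiv e^{-a_v}$ modulo the radical. This proves 1.

If $a_v=1$, the first column of $e$ is $(u,c)$ with $u\in\mathbb T^\times$ and $c\in C$. It is proportional to $(x_v,y_v)$ on the $v$-new part, so $uy_v=cx_v$. If $a_v=-1$, use the second column. Now apply (2.2). ∎

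## 3. Geometric and group-theoretic preliminaries

### Bad reduction

Let $D$ be even, $H=H_D$ and $v\mid N$. Let $\mathcal X_v$ be the $\mathfrak m$-part of the character group of $J^D$ at $v$. The toric part of $H$ is $H^{t,v}=H\cap\mathsf n_vH[1/\ell]$. By [Gr], it is the orthogonal complement of $\ker\mathsf n_v$ for the Weil pairing, and
$$H/\ker\mathsf n_v\cong\mathcal X_v,\qquad H^{t,v}\cong\mathrm{Hom}(\mathcal X_v,\mathbb Z_\ell).$$
The operator $\mathsf n_v$ induces the monodromy pairing, and $H^{t,v}/\mathsf n_vH$ is the $\mathfrak m$-part of the component group.

We use the Deligne–Rapoport and Čerednik–Drinfeld descriptions of $\mathcal X_v$; see [R2, §§3–4], [Bu] and [He]. They are compatible with Hecke operators and degeneracy maps away from $v$.

* **(G1)** If $v\nmid D$, then $\mathcal X_v\cong H_{Dv}$. The monodromy pairing is induced by the diagonal pairing on divisors whose weights are the orders of the unit groups modulo $\pm1$.
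* **(G2)** If $v\mid D$, the character group is the group of cycles of a graph with edge set $\mathrm{Cl}(\mathcal O_{D/v})$. Dually, $H^{t,v}$ is the $v$-new quotient of the $\mathfrak m$-part of the module of $\mathbb Z_\ell$-valued functions on this set.

### Auxiliary level

Given a prime $r\nmid N\ell$ and a sign $a_r$, we can repeat all constructions at level $Nr$. We write $H_S(Nr)$, and so on. Projection to the $r$-old forms maps $\mathbb T(Nr)$, $\mathcal A(Nr)$ and $R_S^k(Nr)$ onto their counterparts at level $N$.

Let $\alpha$ and $\beta=\alpha w_r$ be the degeneracy maps, and put
$$j_r=\alpha^*-a_r\beta^*.$$
A character $\chi$ of $H_D(N)$ kills $\alpha_*H_D(Nr)$ if and only if $j_r\chi=0$. For squarefree $Q$ prime to $N\ell$, put $j_Q=\prod_{r\mid Q}j_r$.

Call $(S,N)$ **stable** if $N/S$ is divisible by three primes $r_1,r_2,r_3\equiv-1\pmod\ell$ with signs $+1,+1,-1$.

**Lemma 3.1.**

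1. *If $(D,N)$ is stable, then $H_D^\circ=H_D$.*
2. *Let $\ell\ge5$. Then $H_D^\circ=H_D$ unless the sets $\{u:a_u=1\}$ and $\{u:u\mid D\}$ differ in exactly one prime $v$. In that case $H_D/H_D^\circ$ has trivial Galois action. It is $\mathbb Z_\ell/(v+1)$ if $v\mid D$, and $\mathbb Z_\ell/(v-1)$ otherwise.*

*Proof.* By strong approximation, a congruence character of $\ell$-power order is a sum of characters $\chi_v$ of the local norm one groups $\mathcal O_{D,v}^1$. Let $v\neq\ell$. Then $\chi_v=0$ if $v\nmid N$. It factors through $\mathbb F_v^\times$ if $v\mid N/D$, and through the norm one group of $\mathbb F_{v^2}$ if $v\mid D$. In particular it is invariant under conjugation by $\mathcal O_{D,v}^\times$.

In the stable case $\chi_{r_1}=\chi_{r_3}=0$. The involution $w_{r_1}w_{r_3}$ is conjugation by an element of $\mathcal O_D$ of norm $r_1r_3$. This norm is a square in $\mathbb Z_\ell^\times$, so the element also fixes $\chi_\ell$. Thus $w_{r_1}w_{r_3}$ fixes every congruence character of $\ell$-power order. It acts by $-1$ on $H_D$, which proves 1.

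If $\ell\ge5$, the abelianization of $\mathcal O^1_{D,\ell}$ has order prime to $\ell$. Each remaining $\chi_v$ kills elliptic and parabolic elements and is Eisenstein. It is negated by $w_v$ and fixed by the other involutions. The covering it defines is a Shimura curve over $\mathbb Q$ with deck transformations defined over $\mathbb Q$. This proves 2. ∎

**Lemma 3.2.** *Let $(D,N)$ be stable and $v\mid N$. If $v\nmid D$, then $H_D^{t,v}=\mathsf n_vH_D$. If $v\mid D$, then $H_D^{t,v}$ is the $v$-new quotient of $H_{D/v}$, compatibly with $\alpha_*$.*

*Proof.* The level of the definite order in (G1) or (G2) is divisible by some $r\in\{r_1,r_2\}$. The weights divide 12. If $\ell=3$ they are prime to 3, because $r$ is inert in $\mathbb Q(\sqrt{-3})$. So the diagonal pairing is perfect over $\mathbb Z_\ell$. Moreover, every divisor on which $w_r=-1$ has degree zero. Both assertions now follow from (G1) and (G2). ∎

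### A criterion for congruence

We use two published theorems.

* **Prasad–Rapinchuk [PR].** Let $\mathcal S$ be a set of primes not dividing $D$ that contains all but finitely many primes of an invertible residue class. Then every finite index subgroup of the norm one group $\Gamma[1/\mathcal S]$ of $\mathcal O_D[1/\mathcal S]$ is a congruence subgroup. (Their Margulis–Platonov hypothesis is known for quaternion algebras.)
* **Moore [Mo].** If $\ell$ is odd and $\ell\nmid r-1$, every topological central extension of $\mathrm{SL}_2(\mathbb Q_r)$ by a finite $\ell$-group splits.

**Lemma 3.3.** *Let $\chi$ be a character of $\Gamma$ of $\ell$-power order. Suppose that for all but finitely many primes $r\equiv-1\pmod\ell$ there is a character $\chi'$ of $\Gamma$ such that $\alpha^*\chi-\beta^*\chi'$ is congruence at level $Nr$. Then $\chi$ is congruence.*

*Proof.* Choose a principal congruence subgroup $\Gamma'$, of level $n$, for which $Z=\chi(\Gamma')$ is minimal. Let $\mathcal S$ consist of the primes $r\nmid nN\ell$ satisfying the hypothesis.

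Consider the group of norm one elements $\gamma$ such that $\chi$ and its $\gamma$-conjugate agree on some congruence subgroup. It contains $\Gamma$. For $r\in\mathcal S$, it also contains the stabilizer of an adjacent vertex in the tree at $r$. By strong approximation it therefore contains $\Gamma[1/\mathcal S]$.

Let $\Lambda\subset\Gamma[1/\mathcal S]$ be the principal congruence subgroup of level $n$. As $\Gamma''$ runs over the congruence subgroups of $\Gamma'$, the groups $\Gamma''\cap\ker\chi$ define a group topology on $\Lambda$. The completion is a central extension
$$1\to Z\to\widetilde\Lambda\to U^{\mathcal S}\times{\prod_{r\in\mathcal S}}'\mathrm{SL}_2(\mathbb Q_r)\to1,$$
where $U=U^{\mathcal S}\times\prod_{r\in\mathcal S}\mathrm{SL}_2(\mathbb Z_r)$ is the congruence completion of $\Gamma'$. The closure of $\Gamma'$ in $\widetilde\Lambda$ is $Z\times U$, with first projection $\chi$.

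By Moore's theorem the extension splits over each $\mathrm{SL}_2(\mathbb Q_r)$. This splitting agrees with the given one on $\mathrm{SL}_2(\mathbb Z_r)$, which has no character of order $\ell$. It commutes with the lifts of the other factors, because $\mathrm{SL}_2(\mathbb Q_r)$ is perfect. So the splittings combine, and $\chi|_{\Gamma'}$ extends to a homomorphism $\Lambda\to Z$. By Prasad–Rapinchuk it is congruence. ∎

## 4. The Heegner point argument

**Theorem 4.1.** *Let $W$ be a simple $\mathcal A$-quotient of $H_D$ in which $H_D^{t,v}$ maps to zero for every $v\mid N$. If $W\cong\mu_\ell$, assume $D>1$. Then the resulting character $\chi:\Gamma\to W$ is congruence.*

*Proof.* Write $X=X^D$ and $J=J^D$. Let $\phi:J'\to J$ be the isogeny of degree $\ell$ with $T_\ell J'=\ker(T_\ell J\to W)$. Its kernel is $W$, and it induces an isomorphism on the tori at all bad primes. Let $\delta$ be its Kummer map.

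**Step 1: local conditions.** Call a local class *finite* if it is unramified, when $W=\mathbb Z/\ell$, or is the Kummer class of a unit, when $W=\mu_\ell$. This can be tested after an unramified extension. We claim that all local values of $\delta$ are finite.

After an unramified extension, use the Raynaud uniformizations $J=G/Y$ and $J'=G'/Y'$. If $G'\to G$ is an isomorphism, then $\phi$ is surjective on points. Otherwise $Y'=Y$, and $G'\to G$ is pulled back from an isogeny between the abelian scheme quotients. Its fibres are then torsors under the finite flat model of $W$. This model is $\mathbb Z/\ell$ or $\mu_\ell$, since it is defined over $\mathbb Z_v$ and $\ell$ is odd. The claim follows.

At $p\mid D$ the reduction is purely toric and split over $\mathbb Q_{p^2}$, so the first case applies. Hence, over $\mathbb Q_{p^2}$, the map $\delta$ is zero and $W=Y/Y'$ is constant.

**Step 2: derivative classes.** Fix a prime $r_0\nmid 2N$ with $r_0\equiv-1\pmod\ell$. Choose an imaginary quadratic field $K$, of discriminant less than $-4$ and prime to $\ell$, in which the primes dividing $Dr_0$ are inert and those dividing $N/D$ split.

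Choose an inert prime $s\nmid2N\ell r_0$ so large that every entry of the matrix of $T_s$ on the supersingular points of $X$ modulo $r_0$ is at least 2. This is possible by the Ramanujan bound.

Let $\mathcal P$ be the set of inert primes $r\nmid Ns$ with $r\equiv-1\pmod\ell$, and let $m$ range over their squarefree products. Let $L_m=K[s^2m]$ be the ring class field, and put $L=L_1$. Then $\mathrm{Gal}(L_m/L)=\prod_{r\mid m}\langle\sigma_r\rangle$, with $\sigma_r$ of order $r+1$. The group $\Delta=\mathrm{Gal}(L_m/K[sm])$ has order $s$, is independent of $m$, and lies in inertia at $s$. Inert primes not dividing $sm$ split completely in $L_m/K$.

There are Heegner points $z_m\in X(L_m)$ with the following standard properties [Ne].

* The $\sigma_r$-orbit of $z_{mr}$ is the divisor $T_rz_m$.
* At every prime above $r$, each point of this orbit reduces to $\mathrm{Fr}(\bar z_m)$, where $\mathrm{Fr}$ is the $r$-power Frobenius.
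* The $\Delta$-orbit of $z_1$ consists of $s$ of the $s+1$ points of $T_sz$, for a Heegner point $z$ of conductor $s$.

For a $\Delta$-module $A$, let $A^\sharp$ be the kernel of the norm on $A\otimes\mathbb Z_{(\ell)}$. Since $\Delta$ acts trivially on $W(L_m)$, the map $\phi:J'(L_m)^\sharp\to J(L_m)^\sharp$ is injective. For the same reason, restriction identifies $H^1(L,W)^\sharp$ with the $\mathrm{Gal}(L_m/L)$-invariants of $H^1(L_m,W)^\sharp$.

Fix $\sigma\in\Delta$. Put
$$P_m=(\sigma-1)z_m,\qquad \mathsf D_m=\prod_{r\mid m}\sum_{i=1}^r i\sigma_r^i,\qquad Q_m=\mathsf D_mP_m\in J(L_m)^\sharp.$$
For $r\in\mathcal P$, both $r+1$ and $T_r$ kill $W$. So $r+1=\phi\,t_1$ and $T_r=\phi\,t_2$ for homomorphisms $t_1,t_2:J\to J'$. Thus
$$(\sigma_r-1)Q_{mr}=\phi\big(t_1\mathsf D_mP_{mr}-t_2Q_m\big).\tag{4.1}$$
Consequently $\delta(Q_m)$ descends to a class $\kappa_m\in H^1(L,W)^\sharp$. At the places $w$ of $L$ these classes satisfy the following conditions (compare [Ho]).

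* **(a)** If $w\nmid m$, then $\kappa_m$ is finite at $w$. If $w\mid D$, it is zero at $w$.
* **(b)** If $w\mid r\mid m$, then $\kappa_m$ is *transverse*: it vanishes over the totally ramified extension of $L_w=K_r$ given by $K[r]$.
* **(c)** If $w\mid r\in\mathcal P$ and $r\nmid m$, then $\kappa_{mr}(\sigma_r)=\pm\kappa_m(\mathrm{Frob}_w)$. Here $\sigma_r$ is lifted to inertia at $w$, and the sign depends only on $W$.

Condition (a) follows from Step 1. Condition (b) holds because the reduction of $Q_m$ is divisible by $r(r+1)/2$ in $J(\mathbb F_{r^2})$.

For (c), choose a preimage $\widetilde Q$ of $Q_{mr}$ under $\phi$. Then $\kappa_{mr}$ is represented by
$$g\mapsto(g-1)\widetilde Q-\phi^{-1}((g-1)Q_{mr}),$$
where the last preimage is taken in $J'(L_{mr})^\sharp$. Evaluate at the lift of $\sigma_r$ and reduce modulo $r$. The first term vanishes. Write $\bar Q_m=\phi(P')$. By (4.1) and the Eichler–Shimura relation, the value is
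$$-\big((r+1)\mathrm{Fr}-\mathrm{Fr}-r\mathrm{Fr}^{-1}\big)P'=-r\,\mathrm{Fr}^{-1}(\mathrm{Fr}^2-1)P'.$$
Since $(\mathrm{Fr}^2-1)P'=\kappa_m(\mathrm{Frob}_w)$, this proves (c).

**Step 3: all $\kappa_m$ vanish.** Suppose not. Conditions (a)–(c) are linear and stable under $\mathrm{Gal}(L/K)$. After extending scalars to a finite field $k$, we therefore obtain a nonzero family satisfying them on which $\mathrm{Gal}(L/K)$ acts by a character $\psi$. This character is nontrivial on $\Delta$. By inflation–restriction, we may view the family as classes
$$\kappa_m\in H^1(K,W_\psi),\qquad W_\psi=W\otimes k(\psi^{-1}).$$
Choose $m$ with $\kappa_m\ne0$.

The extension $L/K$ is unramified outside $s$, and all local cohomology of $W_\psi$ at $s$ vanishes. So (a) and (b) define a Selmer group $\mathrm{Sel}\subset H^1(K,W_\psi)$, with local conditions $\mathcal L_w$. Let $\mathrm{Sel}^*$ be the dual Selmer group. Neither $W_\psi$ nor its Cartier dual has global invariants, so the Greenberg–Wiles formula gives
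$$\dim\mathrm{Sel}-\dim\mathrm{Sel}^*=\sum_w\big(\dim\mathcal L_w-\dim H^0(K_w,W_\psi)\big).$$
The infinite place contributes $-1$, and so does each prime dividing $D$. If $W=\mu_\ell$, then $\ell\nmid D$ by Step 1, and the places above $\ell$ contribute $2$ in total. All other terms are zero. When $W=\mu_\ell$, at least two primes divide $D$. The sum is therefore negative in every case, and there is a nonzero $u\in\mathrm{Sel}^*$.

Let $\xi$ be either $\kappa_m$ or $u$, and let $\mathsf c$ be complex conjugation. The restriction of $\xi$ to $G_{L(\mu_\ell)}$ is a nonzero homomorphism. It and its $\mathsf c$-conjugate transform under $\Delta$ by inverse characters, which are distinct because $s$ is odd. Hence
$$g\mapsto\xi((\mathsf cg)^2)=\xi(\mathsf cg\mathsf c)+\xi(g)$$
is a nonzero homomorphism on $G_{L(\mu_\ell)}$.

A group is not the union of two proper subgroups. So the Chebotarev theorem gives $r\in\mathcal P$, prime to $m$, at which both $\kappa_m$ and $u$ have nonzero unramified localization. By (c), $\kappa_{mr}$ is ramified at $r$. Its local Tate pairing with $u$ is then nonzero at $r$ and zero everywhere else. This contradicts global reciprocity.

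**Step 4: conclusion.** We have shown that $\kappa_1=0$, so $(\sigma-1)z_1\in\phi J'(L)$ for all $\sigma\in\Delta$. Reduce at a prime above $r_0$. By the choice of $s$, the orbit $\Delta z_1$ meets every supersingular point. Pulling back $\phi$ along $x\mapsto x-\bar z_1$ thus gives a $W$-torsor $\mathcal Y$ on $X_{\mathbb F_{r_0^2}}$ in which all supersingular points split. Its geometric class is $\chi$.

We finish with Ihara's gluing argument [Ih]. The special fibre of the curve of level $Nr_0$ consists of two copies of $X$ glued at the supersingular points. On these copies $\alpha=(1,\mathrm{Fr})$ and $\beta=(\mathrm{Fr},1)$. Put $\mathcal Y'=\mathrm{Fr}^*\mathcal Y$. Then
$$\alpha^*\mathcal Y=(\mathcal Y,\mathcal Y'),\qquad \beta^*\mathcal Y'=((\mathrm{Fr}^2)^*\mathcal Y,\mathcal Y').$$
The $r_0^2$-power Frobenius of $\mathcal Y$ identifies the first components. It is the identity on the supersingular fibres, so it respects the gluing. Passing to the generic fibre gives $\alpha^*\chi=\beta^*\chi'$ for some character $\chi'$ of $\Gamma$. Since $r_0$ was arbitrary, Lemma 3.3 applies. ∎

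## 5. Generation and Ihara's lemma

**Proposition 5.1.** *Let $(D,N)$ be stable. If $D>1$, then $H_D=\sum_{p\mid D}\mathcal A H_D^{t,p}$. If $D=1$, then $H_1\cong M_1$.*

*Proof.* Each $\mathsf n_v$ kills every simple $\mathcal A$-module. By Lemma 3.2, the toric parts at $v\nmid D$ therefore vanish in every simple quotient of $H_D$. The first assertion follows from Theorem 4.1 and Lemma 3.1(1).

For $D=1$, the same argument shows that $H_1$ has no quotient $\mathbb Z/\ell$. By the Weil pairing, $\mathrm{Hom}_{\mathcal A}(H_1,\mu_\ell)$ is the group of rational $\ell$-torsion points of $J_0(N)$ with the prescribed Atkin–Lehner signs. This group is cyclic by a theorem of Ohta [Oh], extended by Yoo [Y2, §2] to the case where $\ell=3$ divides $N$ and $N$ has a prime factor congruent to $-1$ modulo 3. So $H_1$ is generated over $\mathcal A$ by one element of $H_1^-$. Hence $H_1\cong\mathbb T\oplus C=M_1$. ∎

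**Proposition 5.2.** *Let $Q$ be squarefree and prime to $N\ell$, with signs such that $(S,NQ)$ is stable. The image of $\alpha_*:H_S(NQ)\to H_S(N)$ is $H_S(N)$ for odd $S$, and $H_S^\circ(N)$ for even $S$.*

*Proof.* Let $S$ be odd. By strong approximation, any two ideal classes are joined by a path of even length in the $r$-neighbour graph. So a $\mathbb Q_\ell/\mathbb Z_\ell$-valued function killed by $j_r$ is constant. In particular $j_r$ is injective on functions with $w_{r_1}=-1$. If $r_1\mid Q$, apply $j_{r_1}$ first. In either case, a function with the prescribed signs that is killed by $j_Q$ is constant. Duality gives the assertion.

Next let $S=D$ be even, with $(D,N)$ already stable. We show that $\alpha_*$ is surjective. If $D>1$, it is surjective on the toric parts at $p\mid D$, by Lemma 3.2 and the odd case. These generate by Proposition 5.1. If $D=1$, add one prime $r$ at a time. A character killed by $j_r$ extends to the amalgam $\Gamma[1/r]$. It is then congruence by the congruence subgroup property of $\mathrm{SL}_2(\mathbb Z[1/r])$ [Se], hence zero by Lemma 3.1(1).

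Finally let $(D,N)$ be arbitrary, and let $\chi$ be a character of $H_D(N)$. If $\chi$ is congruence, so is $j_Q\chi$, which vanishes by Lemma 3.1(1). If $\chi$ is not congruence, apply Lemma 3.3 three times. This gives $Q'=r_1'r_2'r_3'$, prime to $NQ$, such that $(D,NQ')$ is stable and $j_{Q'}\chi$ is not congruence. By the previous paragraph $j_Qj_{Q'}\chi\ne0$. The operators commute, so $j_Q\chi\neq0$. ∎

In particular, for every prime $r\nmid N\ell$, the Eisenstein $\ell$-part of the kernel of $J^D(N)^2\to J^D(Nr)$ lies in $\Sigma^2$. This is Ihara's lemma at Eisenstein primes.

## 6. Proof of Theorem A

We first work at stable levels. Let $(D,N)$ be stable, and write $H=H_D(N)$ and $M=M_D(N)$.

For any $n\geq1$, choosing a Frobenius element close to complex conjugation gives a prime $r\nmid N\ell$ with
$$r+1\in\ell^n\mathbb Z,\qquad T_r\in\ell^n\mathbb T.\tag{6.1}$$
Give $r$ either sign, and write $H'=H_D(Nr)$ and $M'=M_D(Nr)$. The map $j_r:H\to H'$ is adjoint to the surjection $2\alpha_*$. Its image is therefore saturated, and is the whole $r$-old sublattice of $H'$. Since $\alpha_*j_r=r+1-a_rT_r$, we obtain
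$$\alpha_*(h)\in\ell^nH\quad\text{for every $r$-old }h\in H'.\tag{6.2}$$

**Lemma 6.1.** *If $H_D\cong M_D$ and $v\mid N/D$, then $H_{Dv}\cong R_{Dv}^1$.*

*Proof.* By (G1), (2.1) and (2.2),
$$H_{Dv}\cong\mathsf n_vM_D\cong y_vR_D^0+x_vR_D^2=R^1_{Dv}.\qquad∎$$

**Lemma 6.2.** *Suppose that $H_{Dr}(Nr)\cong R^1_{Dr}(Nr)$ for all primes $r\nmid N$ with $r\equiv-1\pmod\ell$, and for both signs $a_r$. Then $H^\varepsilon\cong M^\varepsilon$ as $\mathbb T$-modules for $\varepsilon=\pm1$.*

*Proof.* Put $k=1+\varepsilon$, so that $M^\varepsilon=R_D^k$. The ideal $R_D^kR_D^{-k}\subset\mathbb T$ spans the $D$-new part of $F$. Choose $m_i\in R_D^k$ and $z_i\in R_D^{-k}$ such that $\sum m_iz_i$ equals $\ell^b$ on that part. Choose $r$ as in (6.1), with $n>b$ and $a_r=\varepsilon$.

By Lemma 2.2 and (G1), the $r$-new quotient of $M'^\varepsilon$ is $R^1_{Dr}(Nr)$, and that of $H'^\varepsilon$ is $H_{Dr}(Nr)$. The hypothesis and (6.2) thus give a $\mathbb T(Nr)$-linear surjection
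$$\pi:M'^\varepsilon\to H^\varepsilon/\ell^nH^\varepsilon.$$
Use tildes for lifts to level $Nr$, and lift $\pi(\tilde m_i)$ to $h_i\in H^\varepsilon$. For $m\in M^\varepsilon$ and any lift $\tilde m$, the identities $(\tilde m_i\tilde z_i)\tilde m=(\tilde m\tilde z_i)\tilde m_i$ give
$$\ell^b\pi(\tilde m)\equiv\sum_i(mz_i)h_i\pmod{\ell^n}.$$
Hence $\theta(m)=\ell^{-b}\sum_i(mz_i)h_i$ defines a $\mathbb T$-linear map $M^\varepsilon\to H^\varepsilon$, and $\theta(m)\equiv\pi(\tilde m)$ modulo $\ell$. By Nakayama's lemma $\theta$ is surjective. The ranks agree, so it is an isomorphism. ∎

The next lemma determines the relative position of the two eigenspaces.

**Lemma 6.3.** *Fix $D$ and its signs. Suppose that $H_D^\pm\cong M_D^\pm$ as Hecke modules at every stable level. Then $H_D\cong M_D$ as Galois modules at every stable level.*

*Proof.* Fix $\varepsilon$. Choose $n$ with $\ell^n\in BC$, and choose $r$ as in (6.1) with $a_r=-\varepsilon$. An isomorphism $M'^\varepsilon\cong H'^\varepsilon$ extends uniquely to a Galois isomorphism $M'[1/\ell]\cong H'[1/\ell]$. Identify these spaces. We claim that $\alpha_*M'\subset H$.

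It suffices to consider $m\in M'^{-\varepsilon}$. The vector $e^\varepsilon\mathsf n_rm$ is $r$-new and lies in $M'^\varepsilon=H'^\varepsilon$. Lemma 2.2(1), applied to the $r$-new sublattice of $H'$, shows that $\mathsf n_rm\in H'^{\,t,r}$. By Lemma 3.2, and by Lemma 2.2(1) for the $r$-new quotient,
$$H'^{\,t,r}=\mathsf n_rH'=\mathsf n_rH'^{-\varepsilon}.$$
So there is $h\in H'^{-\varepsilon}$ with $\mathsf n_r(m-h)=0$. Since $\mathsf n_r$ is injective on the $(-\varepsilon)$-eigenspace of the $r$-new part, $m-h$ is $r$-old.

For $g\in e^\varepsilon\mathcal A(Nr)e^{-\varepsilon}$, the vector $g(m-h)$ is an $r$-old element of $H'$. By (6.2), $g\,\alpha_*(m-h)\in\ell^nH$. Hence $BC\,\alpha_*(m-h)\subset\ell^nH$. As $\ell^n\in BC$, we get $\alpha_*(m-h)\in H$, which proves the claim.

Now $\alpha_*M'\cong M$ and $\alpha_*H'^\varepsilon=H^\varepsilon$. We have thus constructed Galois embeddings $\theta_\pm:M\to H$ with $\theta_\varepsilon(M^\varepsilon)=H^\varepsilon$. Write $\theta_-=\lambda\theta_+$, with $\lambda$ a unit of the $D$-new part of $F$. Then $\lambda H^+\subset H^+$ and $\lambda^{-1}H^-\subset H^-$. So both $\lambda$ and $\lambda^{-1}$ are integral over $\mathbb Z_\ell$. Taking determinants gives $\theta_+(M^-)=\lambda^{-1}H^-=H^-$. Thus $\theta_+$ is an isomorphism. ∎

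**The induction.** We prove $H_D\cong M_D$ simultaneously for all stable levels and all signs. We induct first on the number of primes $v\mid D$ with $v\equiv1\pmod\ell$, and then on the total number of primes dividing $D$. The case $D=1$ is Proposition 5.1.

*Suppose that some $v\mid D$ satisfies $v\equiv1\pmod\ell$.* For each $r$ as in Lemma 6.2, the inductive hypothesis applies to $Dr/v$ at level $Nr$. Lemmas 6.1, 6.2 and 6.3, in that order, give the result for $D$.

*Suppose that $D>1$ has no such prime.* Let $p\mid D$. By induction and Lemma 6.1, $H_{D/p}\cong R^1_{D/p}$. Taking $p$-new quotients and using Lemmas 2.2 and 3.2 gives
$$H_D^{-a_p}\cong H_D^{t,p}\cong M_D^{-a_p}.\tag{6.3}$$
If both signs occur among the $a_p$ with $p\mid D$, Lemma 6.3 finishes the proof.

Otherwise $a_p=-\varepsilon$ for all $p\mid D$. Proposition 5.1, Lemma 2.2(1) and Nakayama's lemma give $H_D=\mathcal AH_D^\varepsilon$. Let $D$ have $2d$ prime factors. By Lemma 2.2(2),
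$$M_D=\Big(\prod_{p\mid D}x_p\Big)(C^d\oplus C^{d+1})\quad(\varepsilon=-1),\qquad M_D=\Big(\prod_{p\mid D}y_p\Big)(B^d\oplus B^{d-1})\quad(\varepsilon=+1).$$
In both cases $M_D=\mathcal AM_D^\varepsilon$. So (6.3) extends to an isomorphism $H_D\cong M_D$.

This completes the induction. By Lemma 6.1, part 2 of Theorem A also holds at stable levels.

**Arbitrary level.** Choose $Q$ such that $(S,NQ)$ is stable. By Proposition 5.2, the projection of $H_S(NQ)$ to the forms of level dividing $N$ is isomorphic to $H_S^\circ(N)$ for even $S$, and to $H_S(N)$ for odd $S$. The same projection of $R_S^k(NQ)$ is $R_S^k(N)$. This proves parts 1 and 2.

Since $M_1=\mathcal Ae^-$, we have $\mathrm{Hom}_{\mathcal A}(M_1,M_D)=M_D^-=R_D^0$. Part 3 follows from Faltings' isogeny theorem. ∎

## 7. Proof of Theorem B

Let $N=pq$. There are only finitely many Eisenstein maximal ideals. By Faltings' theorem and approximation, it suffices to construct the required map of Tate modules at each of them. Hecke equivariance is automatic, by the Eichler–Shimura relation and strong multiplicity one.

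Fix $\ell\ge5$ not dividing $\gcd(p-1,q-1)$. The $\mathfrak m$-part of $T_\ell J_0(pq)^{\rm new}$ is the new quotient $H_1^{\rm new}$ of $H_1$.

**Signs $(a_p,a_q)=(-1,-1)$.** For each $v$, either $x_v=0$ or Lemma 2.2 gives $x_v\in y_vB$. Hence $B\subset CB^2\subset\mathfrak mB$, so $\mathcal F$ is empty.

**Signs $(1,1)$.** By symmetry assume $p\not\equiv1\pmod\ell$. Then $y_p^2\in BC^2\subset\mathfrak mC$, so $C=y_q^2\mathbb T$. Therefore
$$R^0_{pq}=x_p(y_q\mathbb T+x_qC)=x_py_q\mathbb T,\qquad R^2_{pq}=x_p(y_qC+x_qC^2)=x_py_qC.$$
Thus $M_{pq}=x_py_qM_1$. By Theorem A and Lemma 3.1(2), $H_{pq}\cong H_1^{\rm new}$. These signs contribute nothing to the kernel.

**Signs $(1,-1)$.** If $\ell\nmid q+1$, there are no newforms of level $pq$ in $\mathcal F$. Assume $\ell\mid q+1$. Then $x_q^2\in\mathfrak mB$, so $B=x_p^2\mathbb T$. In particular $t=y_p/x_p$ is defined. Lemma 2.2 and (2.2) give
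$$M_{pq}=x_py_q\big(\mathbb T\oplus(C+t\mathbb T)\big).\tag{7.1}$$

Identify $H_1^\circ$ with $\mathbb T\oplus C$. By Lemma 3.1(2), $H_1=\mathbb T\oplus H_1^+$. We claim that
$$H_1^+=C+t\mathbb T.\tag{7.2}$$
Proposition 5.2 for $S=1$ and $S=p$, together with (G1), gives $\mathsf n_pH_1=\mathsf n_pH_1^\circ$. By (2.1), this proves the inclusion $\subset$ in (7.2).

For the other inclusion, let $\mathcal C_{\mathfrak m}$ be the $\ell$-part of the group generated by the class of $(1-w_p)(1+w_q)(\infty)$. It is isomorphic to $\mathbb Z_\ell/(p-1)(q+1)$; see [CL] or [Y2, §2]. The $\ell$-part of $\Phi_p(J_0(pq))$ is cyclic of the same order, generated by the image of $(\infty)-(w_p\infty)$ [Ma, Appendix]. Our divisor specializes to twice that generator. Hence specialization is an isomorphism on $\mathcal C_{\mathfrak m}$.

Let $\widetilde H=\mathbb T\oplus\widetilde H^+$ be the lattice with $\widetilde H/H_1=\mathcal C_{\mathfrak m}$. The specialization isomorphism is
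$$\mathsf n_p:\widetilde H/H_1\xrightarrow{\ \sim\ }H_1^{t,p}/\mathsf n_pH_1.\tag{7.3}$$
Pairing with a point of order $\ell$ in $\mathcal C_{\mathfrak m}$ gives a map $H_1\to\mu_\ell$ with kernel $\mathfrak m\oplus H_1^+$. By the injectivity of (7.3) and orthogonality, this map is nonzero on $H_1^{t,p}$. Therefore $H_1^{t,p}=\mathbb T\cdot(1,t)$. So $t\in H_1^+$, and (7.2) follows.

The surjectivity of (7.3) now says that $x_py_p\mathbb T+x_p^2\widetilde H^+=\mathbb T$. Since $x_py_p\in\mathfrak m$, we get $\widetilde H^+=x_p^{-2}\mathbb T$.

By (7.1), (7.2) and Theorem A, we may identify $H_1^{\rm new}$ with $H_{pq}^\circ$. By Lemma 3.1(2), the inclusion $H_1^{\rm new}\subset H_{pq}$ has quotient $\mathbb Z_\ell/(q+1)$, with trivial Galois action. In particular $H_{pq}^-=\mathbb T^{\rm new}$. Galois stability gives $x_p^2H_{pq}^+\subset\mathbb T^{\rm new}$, so
$$H_1^{\rm new}\subset H_{pq}\subset\widetilde H^{\rm new}.$$
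The quotient $\widetilde H^{\rm new}/H_1^{\rm new}$ is the image of $\mathcal C_{\mathfrak m}$ in $J_0(pq)^{\rm new}$. So these signs contribute a subgroup of $\overline{\mathcal C}$ isomorphic to $\mathbb Z_\ell/(q+1)$.

By symmetry, the signs $(-1,1)$ contribute a subgroup of $\overline{\mathcal C}$ isomorphic to $\mathbb Z_\ell/(p+1)$. ∎

## 8. Proof of Theorem C

If $E[\ell]$ is irreducible, there is nothing to prove. Otherwise, semistability implies that the newform of $E$ lies in $\mathcal F$ for its own signs. Project everything to this form. By Theorem A and optimality, $T_\ell E\cong R_D^0\oplus R_D^2$.

Rescale the basis so that $C=\mathbb Z_\ell$ and $B=\ell^n\mathbb Z_\ell$. Up to homothety, the stable lattices are $\ell^i\mathbb Z_\ell\oplus\mathbb Z_\ell$ for $0\le i\le n$. They correspond to curves $E_i$ with $E_{i+1}=E_i/(\mathbb Z/\ell)$. These isogenies are étale on Néron models, so the Faltings height increases strictly with $i$. If $D=1$, then $E=E_0$ and we are done.

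Let $D$ have $2d>0$ prime factors. The Galois image is open, so we may choose the decomposition groups so that $x_py_p\ne0$ for all $p\mid D$. Order the primes $p_1,\dots,p_{2d}$ so that the integers $t_u=\mathrm{ord}_\ell(x_{p_u}/y_{p_u})$ are nonincreasing. The matrix of $\mathsf n_{p_u}$ on the $i$-th lattice gives
$$\mathrm{ord}_\ell\big(\mathrm{ord}_{p_u}\Delta_{\min}(E_i)\big)=\mathrm{ord}_\ell(x_{p_u}y_{p_u})-|i-t_u|.$$
The least $i\in[0,n]$ maximizing the product is therefore
$$i_0=\min(n,\max(0,t_{d+1})).$$

A generator of $R_D^{2b-2d}$ is obtained by choosing one of $x_p,y_p$ for each $p\mid D$ and correcting the degree by a power of $B$ or $C$. Let $I$ be the set of indices at which $y$ is chosen. Up to a constant independent of $b$, the valuation of this module is
$$g(b)=\min_I\Big(n\max(0,|I|-b)-\sum_{u\in I}t_u\Big)=\sum_{u\le b}\min(0,-t_u)+\sum_{u>b}\min(0,n-t_u).$$
The minimum is attained at $I_b=\{u\le b:t_u>0\}\cup\{u>b:t_u>n\}$. Hence
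$$\mathrm{ord}_\ell R_D^0-\mathrm{ord}_\ell R_D^2=g(d)-g(d+1)=i_0.$$
So $E=E_{i_0}$, which proves part 1.

For part 2, let $p=p_u$. The image of the toric part of $H_D^\circ$ contains $(x_p,y_p)R^1_{D/p}$. If $u\notin I_d$, then $x_pR^1_{D/p}=R^0_D$. If $u\in I_d\subset I_{d+1}$, then $y_pR^1_{D/p}=R^2_D$. In either case the image contains a primitive vector of $T_\ell E$, so it is the whole toric part. The component groups are functorial quotients of the toric parts, and part 2 follows. ∎
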